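\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bn}{\overline\nabla}
\newcommand{\bD}{\overline\Delta}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The last dimension for partial regularity]{Seven is the last dimension for partial regularity of steady Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1988 Struwe proved partial regularity for suitable weak solutions of the steady Navier--Stokes equations in dimension five, and asked what happens in higher dimensions. Dong and Strain settled dimension six. We settle all remaining dimensions. For $n=7$, the $\eps$-regularity theorem holds and the singular set has zero three-dimensional Hausdorff measure. For every $n\ge8$, there are suitable weak solutions in a ball, with zero force and arbitrarily small energy, that are unbounded on every open subset. They satisfy the local energy equality and are strong limits of smooth solutions. In fact a generic limit of smooth solutions is singular everywhere.
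\end{abstract}

\maketitle

\section{Introduction}

We consider the steady Navier--Stokes equations
\begin{equation}\label{NS}
-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \Div u=0
\end{equation}
in an open set $\Omega\subset\R^n$, with $f\in L^2_{\rm loc}$. A \emph{suitable weak solution} is a distributional solution with $u\in H^1_{\rm loc}\cap L^3_{\rm loc}$ and $p\in L^{3/2}_{\rm loc}$ such that
\begin{equation}\label{LEI}
2\int|\nabla u|^2\psi\le\int\Big(|u|^2\Delta\psi+(|u|^2+2p)\,u\cdot\nabla\psi+2f\cdot u\,\psi\Big)
\end{equation}
for all $0\le\psi\in C_c^\infty(\Omega)$. The condition $u\in L^3_{\rm loc}$ gives a meaning to \eqref{LEI}, and is automatic for $n\le6$. A point is \emph{singular} if $u$ is essentially unbounded on each of its neighborhoods.

\subsection*{Previous results}
Following the work of Caffarelli, Kohn and Nirenberg \cite{CKN} on the evolution problem, Struwe \cite{St88} proved for $n=5$ that $u$ is H\"older continuous near every point at which $R^{4-n}\int_{B_R}|\nabla u|^2$ stays small as $R\to0$. Hence the singular set is $\mathcal H^{n-4}$-null. He asked whether this holds in higher dimensions.

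Dong and Strain \cite{DS} proved it for $n=6$. They remarked that six appears to be the limit of their method, and of every existing one, because $H^1\not\subset L^3$ for $n\ge7$. Boundary versions \cite{Ka,DG} and recent refinements such as \cite{LiYu} concern $n\le6$. Tian and Xin \cite{TX} proved gradient estimates for smooth solutions under scale-invariant smallness conditions. To our knowledge, no partial regularity theorem and no counterexample was known for any $n\ge7$.

It was also unknown whether an $H^1$ solution with smooth force can be singular at all; see \cite{Sv} and the introductions of \cite{BGLWX,GLWX2}. Point singularities of size $O(|x|^{-1})$ are removable for $n\ge4$ \cite{BGLWX}, and line singularities of size $O(\mathrm{dist}^{-1})$ are removable for $n\ge5$ \cite{GLWX1}. The wild solutions of Luo \cite{Luo} lie below $H^1$. A separate line of work constructs \emph{some} regular solution for a given force \cite{FR95,FR96,St95,LY}. On $\R^n$ and on the torus this has now been done in every dimension by Wang and Yang \cite{WY}.

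\subsection*{New results}
The answer to Struwe's question is yes for $n=7$ and no for all $n\ge8$.

\begin{theorem}\label{thm7}
Let $n=7$, let $f\in L^q_{\rm loc}(\Omega)$ with $q>7/2$, and let $(u,p)$ be a suitable weak solution. There is an absolute constant $\eps_0>0$ such that $u$ is H\"older continuous near $x_0\in\Omega$ if one of the following holds.
\begin{enumerate}
\item[(i)] For some ball $B_R=B_R(x_0)\Subset\Omega$,
\[
R^{-3}\int_{B_R}|\nabla u|^2+R^{-5}\int_{B_R}|u|^2+R^2\|f\|_{L^{7/2}(B_R)}^2\le\eps_0 .
\]
\item[(ii)] $\limsup_{R\to0}R^{-3}\int_{B_R(x_0)}|\nabla u|^2\le\eps_0$.
\end{enumerate}
The singular set has zero three-dimensional Hausdorff measure.
\end{theorem}

Now let $n\ge8$ and let $B$ be the unit ball of $\R^n$. The Fr\'echet space of vector fields
\[
\mathcal F=\bigcap_{1\le q<(n-1)/2}L^q(B)\ \cap\bigcap_{1\le s<(n-1)/3}W^{1,s}(B)
\]
embeds in $H^1(B)\cap L^3(B)$. Let $\mathcal S$ be the closure in $\mathcal F$ of the set of velocities of smooth solutions of \eqref{NS}, with $f=0$, defined near $\overline B$.

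\begin{theorem}\label{thm8}
Let $n\ge8$. Every $u\in\mathcal S$ is the velocity of a suitable weak solution in $B$ with $f=0$, and equality holds in \eqref{LEI}. For all $u$ in a dense $G_\delta$ subset of $\mathcal S$,
\[
u\notin L^{(n-1)/2}(O)\quad\text{for every nonempty open }O\subset B .
\]
In particular, for every $\eps>0$ there is a suitable weak solution with $f=0$ and
\[
\|u\|_{H^1(B)}+\|u\|_{L^3(B)}+\|p\|_{L^{3/2}(B)}<\eps
\]
whose singular set is all of $B$.
\end{theorem}

For these solutions, as for any $H^1$ function, $R^{4-n}\int_{B_R(x_0)}|\nabla u|^2\to0$ at $\mathcal H^{n-4}$-almost every $x_0$. So Struwe's criterion and all three main theorems of \cite{DS} are false for $n\ge8$.

There is also an elementary singular solution. It is not used in the proofs below.

\begin{prop}\label{explicit}
Let $n=d+1\ge8$ and $\kappa=2(d-4)/d$. For $(x,y)\in\R^d\times\R$ put
\[
u=\frac{\kappa}{|x|^2}\big(x,\,-(d-2)y\big),\qquad p=\frac{(d-2)\kappa-\kappa^2/2}{|x|^2}.
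\]
Then $(u,p)$ is a suitable weak solution on $\R^n$ with $f=0$, singular on the line $x=0$.
\end{prop}

\begin{proof}
Write $u=(v,w)$ and let $x\ne0$. We have $\Div_xv=(d-2)\kappa|x|^{-2}=-\partial_yw$. Since $v$ is a gradient and $p=\Div_xv-|v|^2/2$, the first $d$ momentum equations hold. The last one reduces to $2\kappa+(d-2)\kappa=2(d-4)$.

Locally $|\nabla u|^2+|u|^3+|p|^{3/2}=O(|x|^{-6})$, which is integrable for $d\ge7$. Multiply a test function by a cutoff, depending only on $x$, that removes $\{|x|<\eps\}$. Only $v=O(|x|^{-1})$ is paired with the gradient of this cutoff in the transport terms. So the errors in \eqref{NS} and in the local energy equality are $O(\eps^{d-6})$, and they tend to zero.
\end{proof}

Like the theorems of \cite{St88,DS}, our results are local and involve no boundary condition. We do not claim that singularities occur in boundary value problems with smooth data. Whether singular points can occur at all for $5\le n\le7$ remains open.

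\subsection*{Why seven}
A jet of width $\rho$ and speed $A$ travels a distance $A\rho^2$ before viscosity disperses it. To cross the unit ball it needs $A\gtrsim\rho^{-2}$. For $A=\rho^{-2}$, both $\int|\nabla u|^2$ and $\int|u|^3$ are of order $\rho^{n-7}$. Thus for $n\ge8$ an arbitrarily fast jet costs arbitrarily little energy.

We show that such a jet can be inserted into any smooth solution so that the equations still hold exactly. The jet has Reynolds number at least $\rho^{-1}$, so the main difficulty is to invert the linearized operator. This is done with the identity \eqref{key}, which gives coercivity around any parallel flow with a positive superharmonic profile.

Several tools are borrowed. The multipliers in \eqref{key} are related to the positivity estimates for steady boundary layers \cite{GN}. The splitting into an inner and an outer problem is a standard gluing device. The exponent $(n-1)/2$ is known to be the threshold for local boundedness of passive scalars with divergence-free drift; see Albritton and Dong \cite{AD}. Theorem \ref{thm7} combines the device of using the Sobolev inequality on well-chosen spheres \cite{FR96,BS,AD}, the Hardy space estimate for the pressure \cite{CLMS}, and a compactness argument as in \cite{Lin}.

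We use standard facts about the Stokes system \cite{Ga}: interior regularity, smoothness of bounded solutions of \eqref{NS} with $f=0$, and Ne\v cas' inequality $\|p\|_{L^s}\le C\|\nabla p\|_{W^{-1,s}}$ for $p$ of mean zero on a ball and $1<s<\infty$.

\section{Dimension seven}

In this section $n=7$. For a ball $B_R\Subset\Omega$ define the scale-invariant quantities
\begin{gather*}
a(R)=R^{-5/2}\|u\|_{L^2(B_R)},\qquad E(R)=R^{-3/2}\|\nabla u\|_{L^2(B_R)},\\
N(R)=a(R)+E(R),\qquad F(R)=R\|f\|_{L^{7/2}(B_R)}.
\end{gather*}

\begin{lemma}\label{cacc}
With an absolute constant $C$,
\[
N(R/4)^2\le C\big[N(R)^3+a(R)\big(N(R)+F(R)\big)\big].
\]
\end{lemma}

\begin{proof}
Scale to $R=1$ and omit this argument. Normalize $p$ to have mean zero on $B_1$, which does not affect \eqref{LEI}. Since $H^1\subset L^{14/5}$, Ne\v cas' inequality gives $\|p\|_{L^{7/5}(B_1)}\lesssim N+N^2+F$.

Extend $u|_{B_1}$ to $\tilde u\in H^1_0(B_2)$ with $\|\tilde u\|_{H^1}\lesssim N$, and set
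\[
G=\sum_{i,l}\big(\partial_i\tilde u_l\,\partial_l\tilde u_i-\partial_l\tilde u_l\,\partial_i\tilde u_i\big).
\]
In $B_1$ we have $-\Delta p=G-\Div f$. By \cite{CLMS}, a Jacobian $\partial_i\phi\,\partial_l\psi-\partial_l\phi\,\partial_i\psi$ has norm at most $C\|\nabla\phi\|_2\|\nabla\psi\|_2$ in the real Hardy space. The Riesz transforms are bounded on that space. So the Newtonian potential $p_1$ of $G$ satisfies
\[
\|p_1\|_{W^{2,1}(B_1)}\lesssim N^2 .
\]
The remainder $p_2=p-p_1$ solves $\Delta p_2=\Div f$ in $B_1$. Hence
\[
\|p_2\|_{L^2(B_{1/2})}\lesssim\|p_2\|_{L^1(B_1)}+\|f\|_{L^2(B_1)}\lesssim N+N^2+F .
\]

In \eqref{LEI}, integrate the term with $\Delta\psi$ by parts once, and let radial test functions tend to the indicator of $B_t$. For almost every $t<1$ we get
\begin{equation}\label{sphere}
\int_{B_t}|\nabla u|^2\le\int_{\partial B_t}\big(|u|^3+|p_1||u|\big)+\int_{\partial B_t}\big(|\nabla u|+|p_2|\big)|u|+\int_{B_1}|f||u| .
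\end{equation}
By Fubini's theorem and Chebyshev's inequality we can choose such a $t\in(1/4,1/2)$ with
\[
\|u\|_{H^1(\partial B_t)}^2+\|p_1\|_{W^{2,1}(\partial B_t)}\lesssim N^2,\qquad
\int_{\partial B_t}\big(|\nabla u|+|p_2|\big)|u|\lesssim a(N+N^2+F).
\]
The sphere has dimension six, so $H^1(\partial B_t)\subset L^3$ and $W^{2,1}(\partial B_t)\subset W^{1,6/5}\subset L^{3/2}$. The first term on the right of \eqref{sphere} is therefore $O(N^3)$. The last term is $O(aF)$. Finally $aN^2\le N^3$ and $a(1/4)^2\lesssim aN$.
\end{proof}

\begin{lemma}\label{decay}
There are absolute constants $\theta\in(0,1)$ and $\eps_1,C_1>0$ such that $N(R)\le\eps_1$ implies $N(\theta R)\le\theta^{3/4}N(R)+C_1F(R)$.
\end{lemma}

\begin{proof}
Scale to $R=1$. Consider any sequence of solutions with $0<\nu_i:=N_i(1)\to0$ and $F_i(1)/\nu_i\to0$. Along a subsequence, $u_i/\nu_i$ converges weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$ to a solution of the homogeneous Stokes system. The limit is bounded on $B_{1/2}$ by an absolute constant. Hence $\lim_i a_i(t)/\nu_i\le Ct$ for $0<t\le1$.

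Along this subsequence put $\gamma_k=4^k\limsup_iN_i(4^{-k})/\nu_i<\infty$. Then $\gamma_0=1$, and Lemma \ref{cacc} gives $\gamma_{k+1}^2\le C_2\gamma_k$ with an absolute constant $C_2\ge1$. So $\gamma_k\le C_2$ for all $k$.

Fix $\theta=4^{-k}$ with $C_2\theta<\theta^{3/4}$. If the lemma failed for this $\theta$, there would be solutions with $0<\nu_i\le1/i$ and $N_i(\theta)>\theta^{3/4}\nu_i+iF_i(1)$. As $N_i(\theta)\le\theta^{-5/2}\nu_i$, we would have $F_i(1)/\nu_i\to0$. This contradicts $\gamma_k\le C_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm7}]
Assume (i), and normalize $x_0=0$ and $R=1$. For balls centered at any $x\in B_{1/2}$ we have $N(1/2)\lesssim\eps_0^{1/2}$, and $F(t)\le\eps_0^{1/2}t$ for $t\le1/2$. If $\eps_0$ is small, Lemma \ref{decay} and induction give
\[
N(\theta^k/2)\le\theta^{3k/4}\Big(N(1/2)+C_1\eps_0^{1/2}\theta^{-3/4}\sum_{i<k}\theta^{i/4}\Big)\le\eps_1 .
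\]
Thus $N(t)\lesssim t^{3/4}$. It follows that $H=(f-u\cdot\nabla u)1_{B_{1/4}}$ satisfies
\[
\int_{B_t(x)}|H|\le Ct^{5+\alpha}\quad\text{for all }x\text{ and }t,\qquad\alpha=\min\{1/2,\,2-7/q\}>0 .
\]
The Stokes fundamental solution is $O(|x|^{-5})$ and its gradient is $O(|x|^{-6})$. Summing over dyadic annuli shows that its convolution with $H$ is $C^\alpha$. This convolution differs from $u$ in $B_{1/4}$ by a solution of the homogeneous Stokes system, which is smooth. So $u$ is H\"older continuous near $0$.

Assume (ii), and let $c(R)$ be $R$ times the modulus of the mean of $u$ over $B_R(x_0)$. Poincar\'e's inequality gives $a(R)\lesssim E(R)+c(R)$ and $c(R/2)\le c(R)/2+CE(R)$. Hence $\limsup_kN(2^{-k})\lesssim\limsup_{R\to0}E(R)$. Since $F(R)\to0$, case (ii) reduces to case (i) after decreasing $\eps_0$.

Finally, $|\nabla u|^2\in L^1_{\rm loc}$ implies that $E(R)\to0$ at $\mathcal H^3$-almost every point \cite[\S2.4.3]{EG}.
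\end{proof}

\section{Dimensions eight and higher: reduction to one jet}

From now on $n=d+1$ with $d\ge7$, and $f=0$. Points are $(x,y)\in\R^d\times\R$, and $e$ is the unit vector in the $y$ direction. The symbols $\nabla,\Div,\Delta$ act in $x$. The symbols $\bn,\bD$ act in all $n$ variables.

\begin{prop}[Inserting a jet]\label{insert}
Let $U$ be a smooth solution near $\overline B$, and let $x_0\in\R^d$ with $|x_0|<1$. For small $\rho>0$ there are smooth solutions $U_\rho$ near $\overline B$ such that $U_\rho\to U$ in $\mathcal F$ as $\rho\to0$, and
\[
|U_\rho|\ge c\rho^{-2}|\log\rho|^{10}\quad\text{on }B\cap\{|x-x_0|<\rho\},
\]
with $c>0$ independent of $\rho$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm8}]
Suppose that smooth solutions $u_i$ converge to $u$ in $\mathcal F$. Then $\bn u_i$ converges in $L^2$ and $u_i\otimes u_i$ converges in $L^{3/2}$. By Ne\v cas' inequality the mean-zero pressures converge in $L^{3/2}(B)$, and the limit satisfies $\|p\|_{3/2}\lesssim\|u\|_{H^1}+\|u\|_3^2$. The equations and the local energy equality pass to the limit.

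For a ball $O\subset B$ and an integer $L$, the set
\[
\mathcal S_{O,L}=\{u\in\mathcal S:\ \|u\|_{L^{d/2}(O)}\le L\}
\]
is closed by Fatou's lemma. Let $(x_0,y_0)$ be the center of $O$. For any smooth solution $U$, Proposition \ref{insert} gives $U_\rho\to U$ in $\mathcal S$ with $\|U_\rho\|_{L^{d/2}(O)}\gtrsim|\log\rho|^{10}\to\infty$. Smooth solutions are dense in $\mathcal S$, so $\mathcal S_{O,L}$ has empty interior.

Apply Baire's theorem in the complete metric space $\mathcal S$, using all $L$ and all $O$ with rational center and radius. This gives the dense $G_\delta$ set. The last assertion follows because $0\in\mathcal S$.
\end{proof}

The rest of the paper proves Proposition \ref{insert}.

\subsection*{Setting}
Translate in $x$ so that $x_0=0$. Let $\Sigma=\{|y|<3/2\}$. Choose a ball $B'$ with $B\Subset B'\Subset\Sigma$ such that $U$ is a solution near $\overline{B'}$. Multiply $U$ by a cutoff equal to $1$ near $\overline{B'}$, so that $U\in C_c^\infty(\Sigma)$, and extend it $2\pi$-periodically in $y$. We work with periodic fields, but we need \eqref{NS} only in $B'$.

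Fix an integer $j>d/2+1$. Constants in $\lesssim$ and $\approx$ may depend on $d,j,U,B'$ and on fixed auxiliary functions. They never depend on $\rho$ or on a Fourier index. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$. Throughout, $\rho$ is small and
\[
\ell=\log(1/\rho),\quad\Lambda=\ell^{10},\quad\delta=\Lambda\rho^{d-4},\quad
\jx=(\rho^2+|x|^2)^{1/2},\quad r=\min\{\jx,1\}.
\]

Let $\Phi$ be the convolution of $|x|^{2-d}$ with a nonnegative radial mollifier supported in the unit ball. Then $\Phi>0$, $\Delta\Phi\le0$, and $\Phi=|x|^{2-d}$ for $|x|\ge1$. Define
\[
J(x)=\Lambda\rho^{-2}\Phi(x/\rho),\qquad W=1+J .
\]
The jet will be close to $Je$. We have
\begin{equation}\label{profile}
J\approx\delta\jx^{2-d},\qquad|\nabla^iJ|\lesssim J\jx^{-i},\qquad W\approx1+\delta r^{2-d},\qquad\Delta W\le0 .
\end{equation}

A \emph{weight} is a positive Lipschitz function $\beta$ on $\R^d$ with $|\nabla\beta|\lesssim\beta/r$. We use products and powers of the weights $r$, $W$ and
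\[
b=(\delta W)^{-1/2},\qquad m_k=\min\{|k|r,1\},\qquad\omega_k=|k|W+k^2+r^{-2}\qquad(k\in\mathbb Z\setminus\{0\}).
\]
We also put $m_0=r$. For fixed $\rho$ and $k$, these weights are bounded above and below. Define
\[
\|\phi\|_{i,\beta}=\sum_{l=0}^i\|\beta r^l\nabla^l\phi\| .
\]

\section{The linearization at the jet}

Fix an integer $k\ne0$ and write $m=m_k$, $\omega=\omega_k$, and
\[
P=ikW+k^2-\Delta,\qquad[\phi]_{i,\beta}=\|\phi\|_{i,\beta\omega}+\|\nabla\phi\|_{i,\beta\omega^{1/2}} .
\]
For a perturbation $(v(x),w(x))e^{iky}$ of the parallel flow $We$, the linearized equations are
\begin{equation}\label{lin}
Pv+\nabla p=h,\qquad Pw+v\cdot\nabla W+ikp=g,\qquad\Div v+ikw=0 .
\end{equation}

\begin{prop}\label{linear}
For $h,g\in H^j(\R^d)$, the system \eqref{lin} has a unique solution with $v,w\in H^{j+2}$ and $p\in H^{j+1}$. It satisfies
\[
[v]_{j,b}+[w]_{j,bm}\lesssim\ell^4\big(\|h\|_{j,b}+\|g\|_{j,bm}\big).
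\]
\end{prop}

We first estimate the pressure, and then the scalar operator $P$.

\begin{lemma}\label{pressure}
Every solution in this class satisfies
\[
\|b\nabla p\|+\|bkp\|\lesssim\ell^2\big(\|bh\|+\|bmg\|\big).
\]
\end{lemma}

\begin{proof}
We start with the Hardy inequality
\begin{equation}\label{hardy}
\|W^{1/2}q/r\|\lesssim\ell\big(\|W^{1/2}\nabla q\|+\|W^{1/2}q\|\big),\qquad q\in H^1 .
\end{equation}
Since $r=1$ for $|x|\ge1$, a cutoff reduces this to $q$ supported in $|x|<2$. There $r\approx\jx$ and $W\approx1+\delta\jx^{2-d}$. The summand $1$ is handled by the classical Hardy inequality. For the other summand let $\eps=1/\ell$. Since $\Div(x\jx^{\eps-d})\ge\eps\jx^{\eps-d}$, integration by parts gives
\[
\eps\int\jx^{\eps-d}|q|^2\le2\int\jx^{\eps+1-d}|q||\nabla q| .
\]
Cauchy--Schwarz and $\jx^\eps\approx1$ now give \eqref{hardy}.

Put $a=ikv$ and $q=p/W$. Add the divergence of the first equation in \eqref{lin} to $ik$ times the second. This gives
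\begin{equation}\label{peq}
(k^2-\Delta)p-2a\cdot\nabla W=-\Div h-ikg .
\end{equation}
Test \eqref{peq} with $\bar q$ and take real parts. Since $\nabla p=W\nabla q+q\nabla W$,
\[
\int W\big(|\nabla q|^2+k^2|q|^2\big)-\frac12\int\Delta W\,|q|^2-2\re\int\bar q\,a\cdot\nabla W=\re\int\big(h\cdot\nabla\bar q-ikg\bar q\big).
\]
Next test the first equation in \eqref{lin} with $2\bar a$. The term $\int(k^2-\Delta)v\cdot\bar a$ is purely imaginary, so
\[
2\int W|a|^2+2\re\int W\nabla q\cdot\bar a+2\re\int q\,\bar a\cdot\nabla W=2\re\int h\cdot\bar a .
\]
When we add these two identities, the terms containing $\nabla W$ cancel:
\begin{equation}\label{key}
\begin{split}
\int W\big(|a|^2+|a+\nabla q|^2+k^2|q|^2\big)&+\frac12\int(-\Delta W)|q|^2\\
&=\re\int\big(h\cdot(2\bar a+\nabla\bar q)-ikg\bar q\big).
\end{split}
\end{equation}

Let $I=\|W^{1/2}a\|+\|W^{1/2}\nabla q\|+\|W^{1/2}kq\|$. The left side of \eqref{key} is $\gtrsim I^2$. By \eqref{hardy} and $|k|/m=\max\{|k|,1/r\}$, the right side is $\lesssim\ell I\big(\|W^{-1/2}h\|+\|W^{-1/2}mg\|\big)$. Using \eqref{hardy} once more,
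\[
\|W^{-1/2}\nabla p\|+\|W^{-1/2}kp\|\lesssim\ell I\lesssim\ell^2\big(\|W^{-1/2}h\|+\|W^{-1/2}mg\|\big).
\]
Multiply by $\delta^{-1/2}$.
\end{proof}

\begin{lemma}\label{scalar}
Let $\beta=b$ or $\beta=bm$. For $\phi\in H^{j+2}$ and $0\le i\le j$,
\[
[\phi]_{i,\beta}\lesssim\ell\|\beta P\phi\|+\|P\phi\|_{i,\beta}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the transport term.} Write $\beta=b\sigma$ with $\sigma=1$ or $\sigma=m$. In both cases $|\nabla\sigma|\le\sigma/|x|$. With $\psi=\sigma\phi$,
\[
\int\nabla\phi\cdot\nabla(\sigma^2\bar\phi)=\int\Big(\nabla\psi-\psi\frac{\nabla\sigma}\sigma\Big)\cdot\Big(\nabla\bar\psi+\bar\psi\frac{\nabla\sigma}\sigma\Big).
\]
By Hardy's inequality, the real part is at least $(1-4/(d-2)^2)\|\nabla\psi\|^2$ and the imaginary part is $O(\|\nabla\psi\|^2)$. Taking first the real and then the imaginary part of $\int\sigma^2\bar\phi\,P\phi$, we obtain
\[
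\|\nabla\psi\|^2+|k|\,\|W^{1/2}\psi\|^2\lesssim\|W^{-1/2}\sigma P\phi\|\,\|W^{1/2}\psi\| .
\]
Thus $\|\beta kW\phi\|\lesssim\|\beta P\phi\|$. Consequently $G=(k^2-\Delta)\phi$ satisfies $\|\beta G\|\lesssim\|\beta P\phi\|$.

\emph{Step 2: the viscous terms.} We have $\phi=\Gamma*G$, where the Bessel kernel satisfies
\[
0\le\Gamma(x)\lesssim|x|^{2-d}e^{-|k||x|/2},\qquad\int\Gamma=k^{-2}.
\]
The operator taking $\beta G$ to $\beta(k^2+r^{-2})\phi$ has the kernel
\[
(k^2+r^{-2})\,\Gamma(x-x')\,\beta(x)/\beta(x') .
\]
Write $r=r(x)$ and $r'=r(x')$. By \eqref{profile}, $\beta(x)/\beta(x')\lesssim1+(r/r')^{d/2}$.

Where $r'\ge r/2$, the kernel is $\lesssim(k^2+|x|^{-2})\Gamma(x-x')$. This part is bounded on $L^2$ by Young's inequality and Rellich's inequality $\||x|^{-2}\psi\|\lesssim\|\Delta\psi\|$, which holds for $d\ge5$.

Where $r'<r/2$, we have $r'=\langle x'\rangle<1/2$ and $|x-x'|\ge\jx/2$. There the kernel is $\lesssim(rr')^{-d/2}e^{-|x|/8}1_{\{|x'|<1\}}$, which has Hilbert--Schmidt norm $O(\ell)$. Together with Step 1, this proves
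\begin{equation}\label{zero}
\|\beta\omega\phi\|\lesssim\ell\|\beta P\phi\| .
\end{equation}

\emph{Step 3: derivatives.} Let $\psi\in H^2$ and $\alpha=\beta\omega^{1/2}r^i$. Take the real and imaginary parts of $\int\alpha^2\bar\psi\,P\psi$. The term containing $\nabla\alpha$ is $\lesssim\|\alpha\nabla\psi\|\,\|\alpha\psi/r\|$. Hence
\[
\|\alpha\omega^{1/2}\psi\|+\|\alpha\nabla\psi\|\lesssim\|\alpha\omega^{-1/2}P\psi\|+\|\alpha\psi/r\| .
\]
Apply this to $\psi=\partial\phi$, where $\partial$ is a derivative of order $i$. For $i=0$ the last term is controlled by \eqref{zero}, since $1/r\le\omega^{1/2}$. For $i\ge1$ it is at most $[\phi]_{i-1,\beta}$, and
\[
r^i|P\partial\phi-\partial P\phi|\lesssim|k|W\sum_{l<i}r^l|\nabla^l\phi| .
\]
So $[\phi]_{i,\beta}\lesssim\|P\phi\|_{i,\beta}+[\phi]_{i-1,\beta}$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
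We first prove the estimate for a given solution. Put
\[
D=\|h\|_{j,b}+\|g\|_{j,bm},\qquad\Pi_i=\|\nabla p\|_{i,b}+\|kp\|_{i,b}.
\]
Lemmas \ref{pressure} and \ref{scalar} give
\[
\Pi_0\lesssim\ell^2D,\qquad[v]_{i,b}\lesssim\ell^3D+\Pi_i\quad(0\le i\le j).
\]

For $1\le i\le j$, apply a derivative $\partial$ of order $i$ to \eqref{peq} and test with $\alpha^2\partial\bar p$, where $\alpha=br^i$. Integrate by parts once in the terms containing $h$ and $v\cdot\nabla W$. In the term containing $g$, use $|k|\le m(|k|+1/r)$. We get
\[
\|\alpha\nabla\partial p\|+\|\alpha k\partial p\|\lesssim\|\alpha\partial h\|+\|\alpha m\partial g\|+\|\alpha k\nabla^{i-1}(v\cdot\nabla W)\|+\|\alpha\partial p/r\| .
\]
By \eqref{profile} this yields $\Pi_i\lesssim D+[v]_{i-1,b}+\Pi_{i-1}$. By induction, $\Pi_j+[v]_{j,b}\lesssim\ell^3D$.

Since $m/r\le|k|$, we have $\|v\cdot\nabla W\|_{j,bm}\lesssim[v]_{j,b}$. The second equation in \eqref{lin} then gives $\|Pw\|_{j,bm}\lesssim\ell^3D$. By Lemma \ref{scalar}, $[w]_{j,bm}\lesssim\ell^4D$.

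For existence, regard \eqref{lin} as a map from $\{(v,w)\in H^{j+2}:\Div v+ikw=0\}\times H^{j+1}$ to $H^j$. With $W$ replaced by $1$, it is an isomorphism by the Fourier transform, because $k\ne0$. The terms involving $J$ are compact, because $J$ and its derivatives vanish at infinity. So the map is Fredholm of index zero. It is injective by the estimates, and hence bijective.
\end{proof}

\section{Nonlinear estimates}

\subsection{Function spaces}
For a function $\phi$ on $\R^d$ define its local size by
\[
\phi^*(x)=\big\|\xi\mapsto\phi(x+r(x)\xi)\big\|_{H^j(\{|\xi|<1/2\})} .
\]
For every weight $\beta$ we have
\begin{gather}
|\phi|+r|\nabla\phi|\lesssim\phi^*,\qquad(\phi\psi)^*\lesssim\phi^*\psi^*,\qquad\phi^*\lesssim\|\phi\|_{H^j(\R^d)},\label{star1}\\
\|\beta\phi^*\|\approx\|\phi\|_{j,\beta},\qquad\sup\beta r^{d/2}\phi^*\lesssim\|\phi\|_{j,\beta}.\label{star2}
\end{gather}
The first two bounds in \eqref{star1} are the Sobolev embedding and product inequalities on a fixed ball. For the third, the rescaled function has $L^2$ norm $\lesssim\|\phi\|_\infty$, its $j$th derivatives have $L^2$ norm at most $r^{j-d/2}\|\nabla^j\phi\|$, and we interpolate. The bounds \eqref{star2} follow from a change of variables and Fubini's theorem, since $r$ and $\beta$ vary by bounded factors on each ball $\{x':|x'-x|<r(x)/2\}$.

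We consider real vector fields that are $2\pi$-periodic in $y$, and write $a=\sum_ka_k(x)e^{iky}$. For a velocity $u=(v,w)$ and $k\ne0$ put
\[
A_k=\omega_k\big(v_k^*+m_kw_k^*\big)+\omega_k^{1/2}\big((\nabla v_k)^*+m_k(\nabla w_k)^*\big).
\]
For a force $F=(h,g)$, we call $h_k^*+m_kg_k^*$ the \emph{density} of its $k$th mode. Define Banach spaces by the norms
\begin{align*}
\|u\|_{\cX}&=\sum_{k\ne0}\|bA_k\|,&\|F\|_{\cY}&=\sum_k\|b(h_k^*+m_kg_k^*)\|,\\
\|z\|_{\cX_0}&=\sum_{k\ne0}\big(|k|\|z_k\|_{H^j}+\|\nabla z_k\|_{H^j}\big),&\|F\|_{\cY_0}&=\sum_k\|F_k\|_{H^j}.
\end{align*}
Elements of $\cX$ and $\cX_0$ are required to be divergence free and to have no zero mode. The spaces $\cX_0$ and $\cY_0$ do not depend on $\rho$.

For all $k,l\in\mathbb Z$,
\begin{equation}\label{subadd}
m_{k+l}\le(1+|k|)m_l .
\end{equation}
Hence multiplication by a fixed smooth periodic function of $y$ is bounded on $\cY$, as it is on $\cY_0$. Finally put
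\[
Q(a,u)=a\cdot\bn u+u\cdot\bn a,\qquad|a|_\sharp=\sum_k\sup_x\big((1+|k|)a_k^*+(\nabla a_k)^*\big).
\]
By \eqref{star1} and the algebra property of $H^j$,
\begin{equation}\label{easy}
|U|_\sharp+|e|_\sharp\lesssim1,\qquad\|z\|_{C^1}+|z|_\sharp\lesssim\|z\|_{\cX_0},\qquad\|z\cdot\bn\tilde z\|_{\cY_0}\lesssim\|z\|_{\cX_0}\|\tilde z\|_{\cX_0}.
\end{equation}

\subsection{Products}
Let $\tau=\ell^{-5}$ and $\zeta(x)=\zeta_0(x/\tau)$, where $\zeta_0$ is a fixed smooth function that equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. For a field $a=(a',a'')$ with values in $\R^d\times\R$, put
\[
M(a)=\sum_k(1+|k|)\sup_x\Big(\frac{(a'_k)^*}{\omega_1^{1/2}}+\frac{(a''_k)^*}{W+1/r}\Big).
\]

\begin{lemma}\label{products}
For $u\in\cX$,
\begin{gather}
\|a\cdot\bn u\|_{\cY}\lesssim M(a)\|u\|_{\cX},\label{p1}\\
M(u)+\sup\big(r^2|u|+r^3|\bn u|\big)\lesssim\|u\|_{\cX},\label{p2}\\
\|\zeta Q(a,u)\|_{\cY}\lesssim\tau|a|_\sharp\|u\|_{\cX},\qquad
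\|(1-\zeta)Q(a,u)\|_{\cY_0}\lesssim\delta^{1/2}\tau^{-j-1}|a|_\sharp\|u\|_{\cX}.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
The modes $a_k$ and $u_l$ contribute $a_k'\cdot\nabla u_l+il\,a_k''u_l$ to mode $k+l$ of $a\cdot\bn u$. By \eqref{star1} and \eqref{subadd}, this contribution has density
\begin{equation}\label{dens}
\lesssim(1+|k|)\Big(\frac{(a'_k)^*}{\omega_l^{1/2}}+\frac{|l|(a''_k)^*}{\omega_l}\Big)A_l .
\end{equation}
Since $\omega_l\ge\omega_1$ and $\omega_l\ge|l|(W+1/r)$, summing over $k$ and $l$ proves \eqref{p1}.

Let $\alpha_k=\|bA_k\|$. By \eqref{star2} and \eqref{profile},
\[
A_k\lesssim\alpha_k(\delta W)^{1/2}r^{-d/2}\lesssim\alpha_kW/r .
\]
From the definitions,
\[
\omega_k\ge|k|W,\qquad m_k\omega_k\ge|k|rW,\qquad m_k\omega_k\ge|k|/r .
\]
Therefore
\[
|k|v_k^*\lesssim\alpha_k/r,\qquad|k|w_k^*\lesssim\alpha_k\min\{W,r^{-2}\}.
\]
Together with $\omega_1^{-1/2}\le r$ and \eqref{star1}, this proves \eqref{p2}.

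The expression \eqref{dens} is $\lesssim r(1+|k|)a_k^*A_l$. Also $u_l^*\lesssim A_l/(m_l\omega_l)\le rA_l$. So the contribution of $a_k$ and $u_l$ to $Q(a,u)$ has density
\[
\lesssim r\big((1+|k|)a_k^*+(\nabla a_k)^*\big)A_l .
\]
We have $\zeta^*\lesssim1$, and $\zeta^*$ vanishes unless $r\lesssim\tau$. This gives the first bound in \eqref{p3}, and also $\|(1-\zeta)Q(a,u)\|_{\cY}\lesssim|a|_\sharp\|u\|_{\cX}$.

On the support of $1-\zeta$ we have $m_k\ge r\ge\tau$. There also $b\approx\delta^{-1/2}$, because $\delta\tau^{2-d}\to0$. By \eqref{star2}, a field supported there satisfies $\|F\|_{\cY_0}\lesssim\delta^{1/2}\tau^{-j-1}\|F\|_{\cY}$. This gives the second bound in \eqref{p3}.
\end{proof}

\subsection{The approximate jet}
The flow $Je$ solves \eqref{NS} except for the viscous term $\Delta J$ in its core. We cancel this term by letting the jet slow down and spread.

Let $\Xi$ be the smooth radial vector field on $\R^d$ with $\Div\Xi=-\Delta\Phi/\Phi^2$. It is a constant multiple of $x/|x|^d$ for $|x|\ge1$. Fix a smooth periodic function $\eta$ with $\eta(y)=y$ for $|y|\le3/2$. Define
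\begin{gather*}
V(x)=\rho^{-1}(\Phi\Xi)(x/\rho),\qquad\mu=-\Div V,\\
Z=(V,\eta\mu),\qquad K=Je+Z,\qquad\mathcal E=\eta\,(V\cdot\nabla\mu+\mu^2-\Delta\mu)\,e .
\end{gather*}

\begin{lemma}\label{jet}
In $\Sigma$ the field $K$ is divergence free, and
\begin{equation}\label{Keq}
-\bD K+K\cdot\bn K+\bn\big(\Div V-|V|^2/2\big)=\mathcal E .
\end{equation}
Moreover,
\[
\|\mathcal E\|_{\cY}\lesssim\Lambda^{-1},\qquad\|Q(Z,u)\|_{\cY}\lesssim\Lambda^{-1/2}\|u\|_{\cX},\qquad\|Q(a,K)\|_{\cY}\lesssim\delta^{1/(d-2)}|a|_\sharp .
\]
\end{lemma}

\begin{proof}
In $\Sigma$ we have $K=(V,J+y\mu)$, which is divergence free. The first $d$ components of \eqref{Keq} hold because $V$ is radial, and hence a gradient. By construction $\Div(V/J)=-\Delta J/J^2$, that is, $V\cdot\nabla J+J\mu=\Delta J$. This gives the last component.

Let $t=\rho/\jx\le1$. The decay of $\Phi\Xi$ and \eqref{profile} give
\begin{equation}\label{Vb}
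(\nabla^iV)^*\lesssim\Lambda^{-1}t^dJ\jx^{1-i}\quad(0\le i\le3),\qquad J\jx^2\approx\Lambda t^{d-4}\le\Lambda .
\end{equation}

\emph{The residual.} By \eqref{Vb}, $(V\cdot\nabla\mu+\mu^2-\Delta\mu)^*\lesssim\Lambda^{-1}t^dJ\jx^{-2}$. Also $bJ/\jx\lesssim\jx^{-d/2}$ and $m_0\le\jx$. Hence
\[
\|\mathcal E\|_{\cY}\lesssim\Lambda^{-1}\|t^d\jx^{-d/2}\|\lesssim\Lambda^{-1}.
\]

\emph{The term $Q(Z,u)$.} By \eqref{Vb} and $\omega_1\ge J$,
\[
M(Z)\lesssim\Lambda^{-1}\big(\sup J^{1/2}\jx+1\big)\lesssim\Lambda^{-1/2}.
\]
So \eqref{p1} controls $Z\cdot\bn u$. The other half is $u\cdot\bn Z=(v\cdot\nabla V,\ \eta\,v\cdot\nabla\mu+\eta'w\mu)$. The factors $\eta$ and $\eta'$ act boundedly on $\cY$. Since $m_l\le|l|\jx$,
\[
v_l^*(\nabla V)^*+m_l\big(v_l^*(\nabla\mu)^*+w_l^*\mu^*\big)\lesssim\Lambda^{-1}J\big(|l|v_l^*+m_lw_l^*\big)\lesssim\Lambda^{-1}A_l .
\]
This proves the second estimate.

\emph{The term $Q(a,K)$.} We have
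\[
J^*+V^*+(\nabla V)^*+\mu^*\lesssim J,\qquad(\nabla J)^*+(\nabla\mu)^*\lesssim J/r .
\]
The factors $\nabla J$ and $\nabla\mu$ occur only in the last component of $a\cdot\bn K$. There the weight $m_k\le(1+|k|)r$ cancels the factor $1/r$. So $\|Q(a,K)\|_{\cY}\lesssim|a|_\sharp\|bJ\|$. Finally, by scaling,
\[
\|bJ\|^2=\frac1\delta\int\frac{J^2}{1+J}\lesssim\frac1\delta\int\min\big\{\delta|x|^{2-d},\,\delta^2|x|^{4-2d}\big\}\,dx=C\delta^{2/(d-2)}.\qedhere
\]
\end{proof}

\section{Gluing}

\subsection{Two solution operators}
Fix a smooth periodic function $\chi(y)$ of mean $1$ that vanishes for $|y|\le3/2$. The map $F\mapsto F-\chi F_0$ is bounded on $\cY$ and on $\cY_0$. It removes the zero mode and does not change $F$ in $\Sigma$.

Apply Proposition \ref{linear} to each mode of $F-\chi F_0$. By \eqref{star2}, we obtain a linear operator $\mathcal G:\cY\to\cX$ such that $u=\mathcal GF$ satisfies
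\begin{equation}\label{inner}
-\bD u+Q(We,u)+\bn p=F\quad\text{in }\Sigma,\qquad\|u\|_{\cX}\lesssim\ell^4\|F\|_{\cY}.
\end{equation}
The series for $p$ converges in $L^2$ by Lemma \ref{pressure}. The solution is real by uniqueness.

The linearization at $U$ need not be invertible. However, we need to solve it only in $B'$, with no boundary condition.

\begin{lemma}\label{outer}
There is a bounded linear operator $\mathcal R:\cY_0\to\cX_0$, independent of $\rho$, such that $z=\mathcal RF$ satisfies
\[
-\bD z+Q(U,z)+\bn p=F\quad\text{in }B'
\]
for some $p$.
\end{lemma}

\begin{proof}
Let $z=\mathcal G_0F\in\cX_0$ solve the periodic Stokes system with force $F-\chi F_0$. By the Fourier transform,
\[
|k|\big(|k|\|z_k\|_{H^j}+\|\nabla z_k\|_{H^j}\big)+\|z_k\|_{H^{j+2}}\lesssim\|(F-\chi F_0)_k\|_{H^j}.
\]
The operator $F\mapsto Q(U,\mathcal G_0F)$ is compact on $\cY_0$. Indeed, the modes $z_k$ with $|k|>L$ contribute $O(1/L)$ to its norm. Each remaining mode gives a compact operator by Rellich's compactness theorem, since $U$ has compact support. So
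\[
TF=F+Q(U,\mathcal G_0F)
\]
defines a Fredholm operator on $\cY_0$.

Let $\mathcal N=\{F\in\cY_0:F=0\text{ in }B'\}$. We claim that $T\cY_0+\mathcal N=\cY_0$. This sum is closed, because it contains a closed subspace of finite codimension. Let $\varphi$ be a continuous functional that annihilates it. Test fields are dense in $\cY_0$, so we may regard $\varphi$ as a distribution. It is supported in $\overline{B'}$.

Take a divergence-free $z\in C_c^\infty(\Sigma)$ and a scalar $\psi\in C_c^\infty(\Sigma)$. Let $F$ be $-\bD z+\bn\psi$ minus its translate by $\pi$ in $y$. The translate vanishes on $\Sigma$, and $F_0=0$. So in $\Sigma$ we have $\mathcal G_0F=z$ and $TF=-\bD z+Q(U,z)+\bn\psi$. Since $\varphi(TF)=0$, the field $\varphi$ is divergence free, and de Rham's theorem gives a distribution $\lambda$ with
\[
-\bD\varphi_i-U\cdot\bn\varphi_i+\varphi\cdot\partial_iU+\partial_i\lambda=0\quad\text{in }\Sigma,\qquad1\le i\le n .
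\]
Here we used that $U$ is divergence free near $\overline{B'}$. The set $\Sigma\setminus\overline{B'}$ is connected, so we may take $\lambda=0$ there. Taking the divergence gives
\[
\bD\lambda=\sum_i\big(\partial_iU\cdot\bn\varphi_i-\partial_i(\varphi\cdot\partial_iU)\big).
\]
Thus $\Psi=(\varphi,\lambda)$ solves a linear system with principal part $\bD$ and smooth coefficients. It is therefore smooth, and $|\bD\Psi|\le C(|\Psi|+|\bn\Psi|)$. A solution of this inequality on a connected open set that vanishes on an open subset vanishes identically \cite{Ar}. So $\varphi=0$, which proves the claim.

Choose a finite-dimensional $\mathcal N_0\subset\mathcal N$ with $\cY_0=T\cY_0\oplus\mathcal N_0$, and a closed complement of $\ker T$. These give a bounded linear operator $S$ on $\cY_0$ with $TSF-F\in\mathcal N_0$ for all $F$. Put $\mathcal R=\mathcal G_0S$.
\end{proof}

\subsection{Proof of Proposition \ref{insert}}
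We look for a solution of the form
\[
U_\rho=U+K+u+z,\qquad(u,z)\in\cX\times\cX_0 .
\]
This field is divergence free in $B'$. Use \eqref{Keq}, the equation for $U$, and $K=We-e+Z$. In $B'$, up to a gradient,
\begin{align*}
-\bD U_\rho+U_\rho\cdot\bn U_\rho={}&\big[-\bD u+Q(We,u)\big]+\big[-\bD z+Q(U,z)\big]+\mathcal E+Q(U+z,K)\\
&+Q(Z,u)+u\cdot\bn u+z\cdot\bn z+Q(U-e+z,u).
\end{align*}
By \eqref{inner} and Lemma \ref{outer}, it suffices to solve
\begin{align*}
u&=-\mathcal G\big[\mathcal E+Q(U+z,K)+Q(Z,u)+u\cdot\bn u+\zeta\,Q(U-e+z,u)\big],\\
z&=-\mathcal R\big[z\cdot\bn z+(1-\zeta)\,Q(U-e+z,u)\big].
\end{align*}

Consider the right sides as a map on the closed ball $\|u\|_{\cX}+\|z\|_{\cX_0}\le\ell^{-5}$. Recall that $\Lambda=\ell^{10}$ and $\tau=\ell^{-5}$, and that $\delta$ tends to zero faster than any power of $1/\ell$. By \eqref{inner} and Lemma \ref{jet}, the image of $(0,0)$ has norm
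\[
\lesssim\ell^4\big(\Lambda^{-1}+\delta^{1/(d-2)}\big)\lesssim\ell^{-6}.
\]
By \eqref{easy} and Lemmas \ref{products} and \ref{jet}, the Lipschitz constant of the map on the ball is
\[
\lesssim\ell^4\big(\delta^{1/(d-2)}+\Lambda^{-1/2}+\ell^{-5}+\tau\big)+\ell^{-5}+\delta^{1/2}\tau^{-j-1}\lesssim\ell^{-1}.
\]
For small $\rho$ the map is thus a contraction of the ball into itself, and it has a fixed point. The resulting $U_\rho$ is a bounded weak solution of \eqref{NS} in $B'$ with $f=0$. Hence it is smooth in $B'$.

It remains to check the two conclusions. By \eqref{profile}, \eqref{Vb}, \eqref{p2} and \eqref{easy},
\[
|K|+r|\bn K|\lesssim J,\qquad|u|+r|\bn u|\lesssim\ell^{-5}r^{-2},\qquad\|z\|_{C^1}\lesssim\ell^{-5}.
\]
On $B$ we have $r\approx\jx\ge|x|$, and $J\lesssim\Lambda\rho^\eps|x|^{-2-\eps}$ for every $0<\eps\le1$. Therefore
\[
|U_\rho-U|+|x|\,|\bn(U_\rho-U)|\lesssim\big(\Lambda\rho^\eps+\ell^{-5}\big)|x|^{-2-\eps}\quad\text{on }B .
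\]
Given $q<d/2$ and $s<d/3$, choose $\eps$ with $(2+\eps)q<d$ and $(3+\eps)s<d$. It follows that $U_\rho\to U$ in $L^q(B)\cap W^{1,s}(B)$. So $U_\rho\to U$ in $\mathcal F$.

For $|x|<\rho$ we have $J\gtrsim\Lambda\rho^{-2}$, while $|U|+|Z|+|u|+|z|\lesssim\rho^{-2}$. Hence $|U_\rho|\gtrsim\ell^{10}\rho^{-2}$ there. This completes the proof of Proposition \ref{insert}, and of Theorem \ref{thm8}.\qed

\end{document}
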